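\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Rosenthal's problem]{Almost commuting pairs of contractions: a solution of Rosenthal's problem in the normalized Hilbert--Schmidt norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rosenthal asked in 1969 whether almost commuting matrices are near commuting matrices. For contractions in the normalized Hilbert--Schmidt norm, with estimates independent of the dimension, the answer was known to be positive when one of the matrices is normal. We prove that it is positive for all pairs. The proof attaches a measure on $\C^2$ to a commuting pair in a matrix ultraproduct. A maximum principle on the ADHM variety shows that a small perturbation gives this measure finite energy. For pairs of finite energy, Lagrange interpolation produces exactly commuting matrix models.
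\end{abstract}
\maketitle

\section{Introduction}
Pairs of commuting contractions have a structure theory that longer tuples lack. It begins with And\^o's dilation theorem \cite{Ando} and includes the explicit dilations and functional models of Sau \cite{Sau}. This theory requires the two operators to commute exactly. Rosenthal \cite{Ros} asked whether matrices that commute approximately must be close to matrices that commute exactly, and Halmos \cite{Hal} posed the dimension-free question for the operator norm. In that norm the answer is positive for self-adjoint pairs \cite{Lin} and negative for unitary and for general pairs \cite{Voi,Choi}.

We work with the normalized Hilbert--Schmidt norm $\|X\|_2=(\frac1n\Tr X^*X)^{1/2}$ on $M_n(\C)$. Here the answer is positive for self-adjoint, unitary and normal pairs, see \cite{Gle,FK,HSh} and, for recent quantitative work, \cite{BK}. It suffices that one matrix be normal \cite[Remark 1.1]{Ioa}. The closest earlier work on the general case is due to Ioana \cite{Ioa}. He records that case as open and disproves the variant in which $A$ is to commute with both $B$ and $B^*$. Our main result answers the original question.

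\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $n\ge1$ and $A,B\in M_n(\C)$ are contractions with $\|AB-BA\|_2\le\delta$, then there are $A',B'\in M_n(\C)$ with
$$A'B'=B'A'\quad\text{and}\quad\|A-A'\|_2+\|B-B'\|_2\le\varepsilon .$$
\end{theorem}

We do not claim that $A'$ and $B'$ are contractions. The theorem follows from two results on commuting pairs in a II$_1$ factor, which we now describe.

\subsection{Pairs of finite energy}
Let $(\cM,\tau)$ be the tracial ultraproduct of algebras $M_{n_\iota}(\C)$, where $n_\iota\to\infty$. For a pair $T=(A,B)$ in $L^2(\cM)$ put $\|T\|_2^2=\|A\|_2^2+\|B\|_2^2$. Write $D(X)=\tau(\log|X|)$. We shall see that a commuting pair $T$ in $L^2(\cM)$ determines a probability measure $\nu_T$ on $\C^2$ by
\begin{equation}\label{brown}
D(p(T))=\int\log|p|\,d\nu_T\qquad(p\in\C[z,w]).
\end{equation}
For bounded pairs this is Schultz's joint Brown measure \cite{Sch}.

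Let $\cP_k$ be the space of polynomials of degree at most $k$ in $\lambda=(z,w)$, and let $N_k=\dim\cP_k$. Let $e_k(\lambda)\in\C^{N_k}$ be the vector of monomials, scaled so that $\langle e_k(\lambda),e_k(\lambda')\rangle=(1+\langle\lambda,\lambda'\rangle)^k$.

\begin{definition}
For a probability measure $\nu$ on $\C^2$ with finite second moment, put
$$\cE_k(\nu)=\inf_{g\in SL_{N_k}(\C)}\int\log|g\,e_k|\,d\nu .$$
A commuting pair $T$ in $L^2(\cM)$ has \emph{finite energy} if $\inf_k\cE_k(\nu_T)/k>-\infty$.
\end{definition}

The functionals $\cE_k$ come from the theory of balanced metrics and pluricomplex energy \cite{Don,BB,BBGZ}. A pair of quasinilpotent operators does not have finite energy. Nevertheless the following holds.

\begin{theorem}\label{dense}
Every commuting pair of contractions in $\cM$ is a $\|\cdot\|_2$-limit of commuting pairs of finite energy in $L^2(\cM)$.
\end{theorem}

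The special feature of two operators enters here. The commutator is a moment map for a symplectic form. Consequently, if the eigenvalues of $A$ are hard to move, then $B$ can be moved cheaply, up to similarity, by functions of $A$.

\subsection{The interpolation model}
A pair of finite energy is close to a pair of multiplication operators on a finite subset of $\C^2$, taken with a suitable inner product. This gives the second result.

\begin{theorem}\label{model}
Let $T_0$ be a pair of contractions in $\cM$, and let $T$ be a commuting pair of finite energy with $\|T-T_0\|_2\le\varepsilon\le1/100$. Then some pair $S$ in $\cM$, represented by a bounded sequence of commuting pairs of matrices, satisfies $\|S-T_0\|_2\le C\sqrt\varepsilon$.
\end{theorem}

Here and below $C,c>0$ denote absolute constants unless we say otherwise. In \S\ref{measure} we construct $\nu_T$ and study $\cE_k$. In \S\ref{lifts} we choose good representing matrices, and \S\ref{max} contains the maximum principle. Theorem \ref{dense} is proved in \S\ref{energy}, and Theorems \ref{model} and \ref{main} in \S\ref{interp}. We close with some open problems.

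\section{The joint spectral measure and its energy}\label{measure}
We write $n=n_\iota$, and limits in $\iota$ are taken along the ultrafilter. The algebra $\cU$ of operators affiliated with $\cM$ consists of the sequences $(X_\iota)$ that are bounded in measure, modulo the \emph{null} sequences, which tend to $0$ in measure. A representing sequence is called a \emph{lift}.

Put $\ell(X)=\int_0^1\log(1+s_t(X))\,dt$, where $s_t$ denotes the generalized singular numbers. For matrices over $\cU$ these are computed with $\tau\otimes\Tr$, and on $\cU$ itself $\ell(X)=\tau\log(1+|X|)$. We use the standard facts that $\ell(XY)$ and $\ell(X+Y)$ are at most $\ell(X)+\ell(Y)$, and that $D(XY)=D(X)+D(Y)$ for $X,Y\in\cU$ with finite $\ell$, see \cite{FaKo,HS1}.

A lift is \emph{tame} if $\log(1+|X_\iota|)$ is uniformly integrable. Tame sequences form an algebra containing the $\|\cdot\|_2$-bounded ones. For a tame lift and $\delta>0$ we have $\tau\log(\delta+|X_\iota|^2)\to\tau\log(\delta+|X|^2)$. Hence
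\begin{equation}\label{usc}
\lim D(X_\iota)\le D(X).
\end{equation}
If $X_\iota$ is a polynomial in a parameter with tame coefficients, the former convergence is locally uniform with a logarithmic bound. So \eqref{usc} may be integrated over circles and against Gaussian measures.

Given a bounded sequence of pairs $T_l$ in $L^2(\cM)$, pass to a subsequence and use at index $\iota$ a lift of $T_{l(\iota)}$, where $l(\iota)\to\infty$. If $l(\iota)$ grows slowly enough, any prescribed countable family of bounded numerical limits in $\iota$, computed for $T_l$, converges to its value for the resulting pair. We call that pair a \emph{diagonal limit}.

Let $(e_{ij})$ be matrix units of a unital copy of $M_N(\C)$ in $\cM$. For polynomials $p_1,\dots,p_N$ and $\delta>0$, define on commuting pairs
\begin{equation}\label{F}
F(T)=\sup_{V\in\cM,\ \|V\|\le1}\ \frac12\,\tau\log\Big(\delta+\Big|\sum_ip_i(T)Ve_{1i}\Big|^2\Big).
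\end{equation}
This functional is $\|\cdot\|_2$-continuous and unitarily invariant, and it is the limit of its matrix analogues. The next proposition adapts ideas of Haagerup--Schultz \cite[\S2]{HS2} and Dykema--Schultz \cite{DS} to unbounded pairs.

\begin{proposition}\label{normal}
Let $T$ be a commuting pair in $L^2(\cM)$. There is a pair $T^\natural$ of normal operators with commuting spectral measures such that:
\begin{enumerate}
\item $T^\natural$ is a diagonal limit of pairs $g_lTg_l^{-1}$, with $g_l$ invertible in $\cM$;
\item $\|T^\natural\|_2\le\|T\|_2$, and $F(T^\natural)\le F(T)$ for all functionals \eqref{F};
\item the joint distribution $\nu_T$ of $T^\natural$ satisfies \eqref{brown}.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $h\in\cM$ be positive and invertible. Since $\log\det(\delta+X^*X)$ is plurisubharmonic (psh) in $X$, the function $\zeta\mapsto F(h^\zeta Th^{-\zeta})$ is subharmonic. It depends only on $\operatorname{Re}\zeta$, so it is convex.

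Choose $|z|\le1$ such that $Y=A-z$ is injective, and write $Y=u|Y|$ with $u$ unitary. Then $|Y|T|Y|^{-1}=u^*Tu$. For $X\in\{A,B\}$ let $m_X(a,b)$ be the spectral measure of the vector $X\in L^2(\cM)$ for left and right multiplication by $|Y|$. Then
$$\int(a/b)^2\,dm_X=\|X\|_2^2=\int dm_X .$$
Let $h$ be $|Y|$ truncated to $[1/R,R]$. By dominated convergence, $h^\zeta Xh^{-\zeta}\to|Y|^\zeta X|Y|^{-\zeta}$ in $L^2$ as $R\to\infty$, for $\zeta=\frac12,1$. So $\tilde T=|Y|^{1/2}T|Y|^{-1/2}$ is a limit of pairs similar to $T$, and convexity gives $F(\tilde T)\le F(T)$. Moreover
$$\|X\|_2^2-\|\tilde X\|_2^2=\tfrac12\int(1-a/b)^2dm_X=\tfrac12\|X-u^*Xu\|_2^2 .$$
For $X=A$ this equals $\frac12\||Y^*|-|Y|\|_2^2$. The same transform can be made with $B$ in place of $A$.

Among all finite iterates of these transforms, choose a sequence whose norms tend to the infimum. By the last identity, both self-commutators tend to $0$ in measure. A diagonal limit $T^\natural=(A^\natural,B^\natural)$ is therefore a commuting pair of normal operators. Prescribing countably many $F$ and using continuity, we get (1) and (2). The spectral measure of the vector $B^\natural$ for left and right multiplication by $A^\natural$ lives on the diagonal. So $B^\natural$ commutes with the spectral projections of $A^\natural$.

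Finally take $N=1$ in \eqref{F}. Since $D$ is invariant under similarity, $D(p(T))\le F(T^\natural)\le F(T)$. Letting $\delta\to0$ gives (3).
\end{proof}

Taking $p$ affine in \eqref{brown} determines the distribution of each linear form, so $\nu_T$ is unique. We denote its marginals by $\mu_A,\mu_B$. For a matrix $A$, the same symbol $\mu_A$ denotes the eigenvalue distribution. All Gaussian measures below are complex and centred, and $\gamma_\beta$ is the one on $\C^2$ with covariance $\beta\cdot1$.

\begin{lemma}\label{three}
Let $N=N_k$.
\begin{enumerate}
\item[(a)] If $k=jl$ and $g\in SL_{N_l}$, there is $g'\in SL_N$ with $|g'e_k|\le|ge_l|^j$. In particular $\cE_k/k\le\cE_l/l$.
\item[(b)] For all $k\ge2$, $l\ge1$ and $0<\beta\le1$,
$$\frac{\cE_k(\nu)}{k+3}\le\frac{\cE_l(\nu*\gamma_\beta)}{l}+\frac{\log(N/\beta)}{k}.$$
\item[(c)] Let $h$ be $\nu$-integrable, and suppose that the supremum $\mathcal V$ of
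$$|\det(e_k(\lambda_1),\dots,e_k(\lambda_N))|\,e^{-\sum h(\lambda_i)}$$
is finite. Then $\cE_k(\nu)\le\int h\,d\nu+\frac1N\log\mathcal V+\log(2\sqrt N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) and (b) we may take $g=e^H$ with $H$ Hermitian and traceless. The group $U(3)$ acts irreducibly on $\cP_l$, so every $U(3)$-invariant linear functional of $H$ vanishes.

(a) The map $W:e_k(\lambda)\mapsto e_l(\lambda)^{\otimes j}$ is an isometry. Write $g^{\otimes j}=e^{H_j}$ and $g'=(W^*e^{2H_j}W)^{1/2}$. Then $|g'e_k|=|ge_l|^j$, and Jensen's inequality gives $\log\det g'\ge\Tr W^*H_jW=0$. Now rescale $g'$.

(b) Let $\varphi_t=\frac1l\log|e^{tH}e_l|$, and let $G_t$ be the Gram matrix of the entries of $e_k$ in $L^2(e^{-2(k+3)\varphi_t}d\lambda)$. The weights $(k+3)\varphi_t$ form a psh family of smooth metrics on $\mathcal O(k+3)$ over $\mathbb P^2$. Berndtsson's theorem \cite[Theorem 1.2]{Ber} says that the resulting $L^2$ metrics on $H^0(K_{\mathbb P^2}\otimes\mathcal O(k+3))=\cP_k$ have semipositive curvature. Thus $\log\det G_t$ is concave for real $t$. Its derivative at $0$ vanishes by invariance, and $G_0=\frac{\pi^2}{(k+1)(k+2)}\le1$. Hence there is an orthonormal basis $g'e_k$ for $G_1$ with $|\det g'|\ge1$. The sub-mean inequality and Jensen's inequality give
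$$\log|g'e_k|\le(\log|g'e_k|)*\gamma_\beta\le(k+3)\,\varphi_1*\gamma_\beta+\tfrac12\log(N/\beta^2).$$
Integrate against $\nu$.

(c) Choose nodes $\lambda_i$ attaining at least $\mathcal V/2$. Define $p_i\in\cP_k$ by $p_i(\lambda_j)=\delta_{ij}e^{h(\lambda_i)}$. Cramer's rule gives $|p_i|\le2e^h$. Also $(p_i)=ge_k$, where $1/|\det g|$ is the value attained by the nodes. Rescale $g$ and integrate.
\end{proof}

\section{Lifts with commutators of small rank}\label{lifts}
Let $\cC$ be the set of pairs in $L^2(\cM)$ that have a lift with $\rank[A_\iota,B_\iota]=o(n)$. Such pairs commute.

\begin{lemma}\label{small}
Every commuting pair $(A,B)$ in $\cM$ belongs to $\cC$.
\end{lemma}
\begin{proof}
By a diagonal argument it suffices to find, for each $k$, a lift with $\rank[A_\iota,B_\iota]\le3n/k$. Let $\delta>0$ be small in terms of $k$. By the theorem of von Neumann and Halperin \cite{Halp}, algebraic elements are dense, for the rank metric, in an irreducible continuous ring such as $\cU$. Choose an algebraic $A'$ with $A-A'$ of normalized rank less than $\delta$. The construction of the Jordan form uses only complements of subspaces, so it applies to $A'$. After a similarity in $\cU$, which does not affect our claim, $A'$ has a lift $A'_\iota$ made of Jordan blocks from a fixed finite list.

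Group the blocks into cyclic summands by repeatedly taking the largest remaining block of each eigenvalue. Call a summand long if its dimension is at least $k$, and short otherwise. There are at most $n/k$ long summands. The short ones together involve fewer than $k$ eigenvalues, and only blocks of size less than $k$.

Lift $B$ and write $[A'_\iota,B_\iota]=E_\iota+Z_\iota$, with $\rank E_\iota\le2\delta n$ and $Z_\iota$ null. We drop the index. If $v$ is a cyclic vector of a long summand, the part of $Z$ with range in that summand has the form $\sum_aA'^av\,z_a$ for some rows $z_a$. We have
$$A'^avz_a-vz_aA'^a=\Big[A',\sum_{b<a}A'^{a-1-b}vz_aA'^b\Big].$$
So the long rows of $Z$ equal $[A',Y]$ plus a matrix of rank at most $n/k$. Here $Y$ is a sum of boundedly many terms $c_bZA'^b$ with $c_b$ bounded, and is therefore null. The remaining long columns are treated by transposition.

On the short corner, $A'$ lies in a semisimple algebra $\mathcal A$ whose dimension is bounded in terms of $k$. So $\operatorname{ad}A'$ has a generalized inverse $\Xi\in\mathcal A\otimes\mathcal A^{op}$, bounded uniformly in $\iota$. On this corner $\Xi(Z)$ is null and $[A',B-\Xi(Z)]=[A',\Xi(E)]$, which has rank at most $C_k\delta n$.

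After these null corrections to $B_\iota$, its commutator with $A'_\iota$ has rank at most $(2/k+C'_k\delta)n$. Finally, $A$ has a lift that differs from $A'_\iota$ by rank at most $\delta n$.
\end{proof}

Inequality \eqref{usc} can be strict. The next lemma removes the loss. It is a low-rank version of \'Sniady's regularization \cite{Sni}.

\begin{lemma}\label{attain}
Let $X_\iota(\pi)$ be a polynomial in $\pi\in\C^d$ of bounded degree with tame coefficients, and assume $D(X(\pi))\not\equiv-\infty$. There are $n\times r$ matrices $V_\iota$ and $r\times n$ matrices $W_\iota$ such that $r=o(n)$, the norms $\|V_\iota\|_2,\|W_\iota\|_2,\|V_\iota W_\iota\|_2$ tend to $0$, and
$$D(X_\iota(\pi)+V_\iota W_\iota)\longrightarrow D(X(\pi))$$
in $L^1$ of every nondegenerate Gaussian measure. One choice serves finitely many such families.
\end{lemma}
\begin{proof}
Fix $\pi$ with $D(X)>-\infty$. Let $r=\lceil\theta n\rceil$, and let $V,W$ have independent Gaussian entries of variance $1/n$. By unitary invariance we may take $X_\iota$ diagonal, with its $m$ singular values below $\delta$ listed first. For small $\delta$ we have $m\le r$. By subharmonicity, $\E D(X_\iota+VW)$ does not increase if we delete the entries of $V,W$ outside their leading $m\times m$ corners, and then delete that corner of $X_\iota$. Hence
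$$\E D(X_\iota+VW)\ge\tau\big(1_{\{|X_\iota|\ge\delta\}}\log|X_\iota|\big)+\frac mn\Big(\log\frac mn-C\Big).$$
Letting $\delta\to0$ gives $\lim\E D(X_\iota+VW)\ge D(X)$. On the other hand,
$$D(X_\iota+VW)\le\tau\log(\delta+|X_\iota|)+\ell(VW/\delta),$$
and the mean of the last term is $O(\theta\log(1/\delta))$. Therefore $\lim\E|D(X_\iota+VW)-D(X)|\to0$ as $\theta\to0$. Letting $\theta\to0$ slowly, we can choose $V_\iota,W_\iota$ that give convergence at any prescribed countable set of such $\pi$.

Take this set so that it gives a dense subset of the finite part of the graph of $f(\pi)=D(X(\pi))$. The functions $D(X_\iota(\pi)+V_\iota W_\iota)$ are psh, have uniformly logarithmic growth, and converge at some point. By compactness \cite[\S3.2]{Hor} they converge in $L^1_{\rm loc}$, and then in Gaussian $L^1$, to a psh function $f_\infty$ that dominates their pointwise limit. Upper semicontinuity of $f_\infty$ gives $f_\infty\ge f$, and \eqref{usc} gives $f_\infty\le f$ almost everywhere.
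\end{proof}

\section{A maximum principle on the ADHM variety}\label{max}
In this section $n$ and $r$ are fixed, and no constant depends on them. Let $\mathbb W$ be the space of quadruples $x=(A,B,I,J)$, where $A,B$ are $n\times n$, $I$ is $n\times r$ and $J$ is $r\times n$. Let $|x|$ be the Hilbert--Schmidt norm divided by $\sqrt n$. The group $GL_n$ acts by $g\cdot x=(gAg^{-1},gBg^{-1},gI,Jg^{-1})$. With $I_1$ the first column of $I$, put
$$\Theta(x)=\operatorname{disc}(A)\operatorname{disc}(B)\det(I_1,AI_1,\dots,A^{n-1}I_1),$$
$$Z=\{x:[A,B]+IJ=0,\ \Theta(x)\ne0\}.$$
This is an open part of the ADHM variety, see \cite[Chapters 2 and 3]{Nak}. The symplectic form
$$\Omega(y,y')=\tfrac1n\Tr(y_Ay'_B-y'_Ay_B+y_Iy'_J-y'_Iy_J)$$
identifies $\mathbb W$ isometrically with its dual. For $X\in M_n$, let $X\cdot x$ denote the infinitesimal action. Then $\Omega(X\cdot x,y)$ is the trace pairing of $X$ with the derivative of $[A,B]+IJ$ along $y$. On $Z$ the map $X\mapsto X\cdot x$ is injective, because $I_1$ is cyclic. So $Z$ is a complex manifold whose tangent space $\mathcal T_x$ is the annihilator of the orbit directions. By duality,
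\begin{equation}\label{dual}
\min_X|y'+X\cdot x|=\sup\{|\Omega(y,y')|:y\in\mathcal T_x,\ |y|\le1\}\qquad(y'\in\mathbb W).
\end{equation}

For a measure $\mu$ on $\C$ put
$$R(\mu)=\int\chi\,d\mu+\iint\kappa(z-z')\,d\mu\,d\mu,$$
$$\chi(z)=\sqrt{1+|z|^2},\qquad\kappa(z)=\sum_{s\in\mathbb Z}\frac{\log(e^{-2s}+|z|^2)}{(1+|s|)^3}.$$
The function $\kappa$ is continuous, bounded below and of logarithmic growth. Each term of $R(\mu_A)$ is a continuous psh function of $A$. We also put
$$P_\mu(s)=\mu\otimes\mu\{|z-z'|\le e^{-s}\},$$
$$\rho(\zeta)=\frac1{(1+|\zeta|^2)^2},\qquad d(\zeta)=\frac{|\zeta^2-1|}{1+|\zeta|^2},\qquad f(\zeta)=\frac1{\zeta^2-1}.$$
Note that $|f|=\sqrt\rho/d$.

\begin{definition}
A family of at most $L$ pairs $(p_i,\sigma_i)\in\C\times[e^{-L},L]$ is \emph{$L$-adapted} to $\mu$ if, with $\zeta_i(z)=(z-p_i)/\sigma_i$,
$$\int\rho(\zeta_i)\,d\mu\ge1/L\quad\text{and}\quad\int d(\zeta_i)^{-1}\,d\mu\le L\qquad\text{for all }i.$$
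We then write $f_\xi=\sum_i\xi_if(\zeta_i)$, where the $\xi_i$ are independent standard Gaussians.
\end{definition}

\begin{lemma}\label{poles}
Let $s$ be large, $2\le Q\le s$, and $\int|z|^2d\mu\le s$. There is an $s^6$-adapted family such that the covariance matrix of $(f_\xi(z_1),\dots,f_\xi(z_Q))$ is at least the identity for all $(z_j)$ outside a set of $\mu^{\otimes Q}$-measure at most $\binom Q2(P_\mu(s^2)+4/s)$.
\end{lemma}
\begin{proof}
Let $r(z)$ be the least $r\ge e^{-s^2}$ for which the closed disc of radius $r$ about $z$ has mass at least $1/s$. Outside a set of the stated measure, $|z_j|\le s$ and $|z_j-z_{j'}|\ge r(z_j)$ for all $j\ne j'$.

For $|z|\le s$ we have $r(z)\le2s$. Let $\sigma(z)$ be a power of $2$ in $[r(z)/20,r(z)/10]$. It takes $O(s^2)$ values. By a packing argument, the set where $\sigma(z)=\sigma$ is covered by $s$ discs of radius $40\sigma$. Hence it meets $O(sQ^2)$ squares of a grid of mesh $\sigma/(100Q)$. In each of these squares choose a point $p+\sigma$ with $\int d((z-p)/\sigma)^{-1}d\mu\le CQ$, which is possible by averaging. Since $\int\rho((z-p)/\sigma)\,d\mu\ge c/s$, the pairs $(p,\sigma)$ form an $s^6$-adapted family.

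Given $c_1,\dots,c_Q\in\C$, choose $j$ with $|c_j|$ maximal, and take the pair belonging to the square of $z_j$. The corresponding function $f(\zeta_i)$ has modulus at least $20Q$ at $z_j$, and at most $1$ at the other points. So $\E|\sum_jc_jf_\xi(z_j)|^2\ge\sum_j|c_j|^2$.
\end{proof}

The next proposition is the key step. The matrix $f_\xi(A)$ may be enormous. Even so, whatever an invariant psh function gains by adding it to $B$ can be gained at almost no cost in distance.

\begin{proposition}\label{flow}
There are absolute constants $L_0,c_1$ with the following property. Let $K\ge1$, $L\ge\max(K,L_0)$, $M=L^{-20}$ and $t_0=L^{-c_1}$. Let $x_0\in\mathbb W$ and
$$\Phi(x)=\Phi_0(x)+R(\mu_A)-K|x-x_0|^2,$$
where $\Phi_0$ is psh on $Z$. Assume that $\Phi\le L-|x|^2$, and that $\Phi\to-\infty$ as $\Theta\to0$ on bounded sets. Let $u$ be a $GL_n$-invariant psh function on $\mathbb W$ with
$$-L\le u(A,B+Y,I,J)\le L\big(1+\log(1+|x|)+\ell(Y)\big)\qquad\text{for all }x,Y .$$
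Assume that $S:=\sup_Z(\Phi+Mu)\ge-L$. Then for every $x\in Z$ and every family $L$-adapted to $\mu_A$,
$$\Phi(x)+M\,\E\,u\big(A,B+\sqrt{t_0}\,f_\xi(A),I,J\big)\le S+M/L .$$
\end{proposition}
\begin{proof}
Suppose this fails for some point and some family. Keep the $\sigma_i$ fixed, and let $x$, $p=(p_i)$ and $t\in[0,t_0]$ vary. Let $a_l$ be the eigenvalues of $A$, and put
$$\zeta_{il}=\frac{a_l-p_i}{\sigma_i},\qquad m_i=\avg_l\rho(\zeta_{il}),\qquad U_t(x,p)=\E\,u(A,B+\sqrt t f_\xi(A),I,J).$$
Away from the poles $\zeta_{il}=\pm1$, the function $U_t$ is psh in $(x,p)$. Let $\eta=L^{-5}$ and
$$b=L\log\frac{d^2}{d^2+\eta^2}+\eta(d-1)\le0 .$$
On the Riemann sphere $\rho$ and $d^2$ are smooth, and $d$ vanishes only at $\pm1$, to first order. Hence
\begin{equation}\label{lap}
\Delta b\ge(c\eta/d-CL^{11})\rho\ \text{ off }\pm1,\qquad|\Delta\rho|+|\nabla\rho|^2\le C\rho .
\end{equation}
Choose a smooth $\psi\le0$ with $\psi(\frac1{2L})=-1$, $\psi=0$ on $[\frac1L,1]$ and $|\psi'|+|\psi''|\le CL^2$. On the set where all $m_i\ge\frac1{2L}$, define
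$$G(x,p,t)=\Phi(x)+M\Big[U_t(x,p)-\frac{t}{2Lt_0}+\sum_i\Big(\avg_lb(\zeta_{il})+L^5\psi(m_i)\Big)\Big].$$

\emph{Step 1: the maximum.} At the given point, with $t=t_0$, the terms after $U_t$ total at least $-\frac1{2L}-3L^{-2}$, because $\log(1+\eta^2/d^2)\le2\eta/d$. So $\sup G>S$.

The condition on $m_i$ forces $|p_i|\le L^C(1+|x|)$. Using $\ell(X^{-1})=\ell(X)-D(X)$, we get
$$\ell\big(f(\zeta_i(A))\big)\le CL+C\log(1+|x|)+\avg_l\log\frac1{d(\zeta_{il})}.$$
It follows that
$$U_t+\sum_i\avg_lb(\zeta_{il})\le CL^3\big(1+\log(1+|x|)\big)-L\sum_i\avg_l\log\frac1{d(\zeta_{il})}.$$
So the upper semicontinuous function $G$ attains its maximum, at a point away from the poles with $|x|\le L$. At this point
$$S<G\le S+M\Big(L+L^4+L^5\sum_i\psi(m_i)\Big),$$
so all $m_i>\frac1{2L}$. Also $t>0$, since $G\le\Phi+Mu$ when $t=0$. From now on we work at this point.

\emph{Step 2: the eigenvalues of $A$ are hard to move.} Take a holomorphic disc through $(x,p)$ with tangent $(y,\pi)$, where $y\in\mathcal T_x$. Let $\alpha_l$ be the derivative of $a_l$ along $y$. The functions $\Phi_0$ and $U_t$ satisfy the sub-mean inequality on the disc. So the sum of the remaining terms of $G$, which are smooth, has nonpositive Laplacian at the centre. By \eqref{lap} and $\Delta\chi\ge1/\chi$,
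\begin{multline}\label{levi}
\avg_l\frac{|\alpha_l|^2}{\chi(a_l)}+\avg_{l,m}1_{l\ne m}\,\Delta\kappa(a_l-a_m)|\alpha_l-\alpha_m|^2\\
+M\sum_i\sigma_i^{-2}\avg_l\Big(\frac{c\eta}{d_{il}}-CL^{11}\Big)\rho_{il}|\alpha_l-\pi_i|^2\le4K|y|^2,
\end{multline}
where $\rho_{il}=\rho(\zeta_{il})$ and $d_{il}=d(\zeta_{il})$.

First take $y=0$ and let $\pi$ be a coordinate vector. Since $1/d\le C(1+\rho/d)$, we obtain $\avg_l1/d_{il}\le L^C$.

Next take any $y$, and set $\pi_i=m_i^{-1}\avg_l\rho_{il}\alpha_l$. The term of $\kappa$ with $e^{-s}$ closest to $\sigma_i$ gives $\Delta\kappa(a_l-a_m)\ge cL^{-3}\sigma_i^{-2}\rho_{il}\rho_{im}$. So the second term of \eqref{levi} is at least
$$cL^{-5}\sum_i\sigma_i^{-2}\avg_l\rho_{il}|\alpha_l-\pi_i|^2 .$$
This absorbs the negative terms, as $M=L^{-20}$. What remains of \eqref{levi} yields
$$\avg_l\frac{\rho_{il}}{d_{il}}|\alpha_l-\pi_i|^2\le L^C|y|^2,\qquad|\pi_i|\le2L\avg_l|\alpha_l|\le L^C|y| .$$
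Since $|f|=\sqrt\rho/d$, the Cauchy--Schwarz inequality now gives
\begin{equation}\label{stiff}
\Big|\avg_lf(\zeta_{il})\alpha_l\Big|\le L^C|y|\qquad(y\in\mathcal T_x).
\end{equation}

\emph{Step 3: $B$ is easy to move.} The left side of \eqref{stiff} is $|\Omega(y,y_i)|$, where $y_i=(0,f(\zeta_i(A)),0,0)$. By \eqref{dual} there is $X_i$ with $|y_i+X_i\cdot x|\le L^C$. The curve $\zeta\mapsto e^{\zeta X_i}\cdot(x+\zeta y_i)$ lies in $Z$ for small $\zeta$, and the $a_l$ are constant along it. By invariance of $u$, the value of $U_t(\cdot,p)$ on this curve is $U_t(x+\zeta y_i,p)$, which is smooth in $\zeta$ because $t>0$. The argument of Step 2 gives
$$M\,\partial_\zeta\bar\partial_\zeta U_t(x+\zeta y_i,p)\big|_{\zeta=0}\le K|y_i+X_i\cdot x|^2\le L^C .$$
Summing over $i$ and using the heat equation, we get $\partial_tU_t\le L^C$, with $C$ independent of $c_1$. But maximality at $t>0$ requires $\partial_tU_t\ge1/(2Lt_0)$. This is a contradiction when $c_1$ is large.
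\end{proof}

\section{Pairs of finite energy -- proof of Theorem \ref{dense}}\label{energy}
Fix a commuting pair of contractions $T_0$ in $\cM$ and a large integer $K$. Let $k\ge K$ and $N=N_k$. Let $\cE^\flat_k$ be defined like $\cE_k$, with $g$ restricted to $\mathcal G=\{g\in SL_N:\|g\|<e^{k^2}\}$. On $\mathcal G$ we have $\|g^{-1}\|\le e^{k^4}$. We use the Kiselman--Loeb minimum principle \cite{Loeb} in the following form: if $\phi(x,g)$ is psh on $\C^d\times SL_N$ and invariant under left multiplication of $g$ by $SU(N)$, then $\inf_{g\in\mathcal G}\phi(x,g)$ is psh or identically $-\infty$.

Let $\gamma$ be a product Gaussian on $\C^2$ with both variances in $(0,1]$. Put
$$\Psi_\gamma(T)=\frac1k\cE^\flat_k(\nu_T*\gamma)+R(\mu_A)+R(\mu_B)-K\|T-T_0\|_2^2,\qquad\Sigma(k,\gamma)=\sup_{T\in\cC}\Psi_\gamma(T).$$
Each of the first three terms is at most $C(1+\|T\|_2)$. In particular $\Psi_\gamma(T)\ge-K$ implies $\|T\|_2\le C$. We show that the smoothing can be reduced at little cost.

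\begin{proposition}\label{step}
There is an absolute constant $c_2$ with the following property. Suppose $\gamma$ is obtained from $\gamma'$ by increasing one variance by $t'\le k^{-c_2}$, and $\Sigma(k,\gamma)\ge-K/2$. Then $\Sigma(k,\gamma')\ge\Sigma(k,\gamma)-C/k$.
\end{proposition}
\begin{proof}
By symmetry we may assume that the variance in question is that of $w$. For $0\le\theta\le1$ let $\Psi=(1-\theta)\Psi_\gamma+\theta\Psi_{\gamma'}$ and $\Sigma(\theta)=\sup_\cC\Psi$. We shall find $M$, the reciprocal of an integer depending only on $k$, such that
\begin{equation}\label{incr}
\Sigma(\theta+M)\ge\Sigma(\theta)-CM/k\quad\text{whenever }\theta\le1-M\text{ and }\Sigma(\theta)>-K .
\end{equation}
Iterating \eqref{incr} proves the proposition.

\emph{Step 1: matrix versions.} For $c\in\C^N$ let $p_c=c^{\mathsf T}e_k$, evaluated on matrices with $A$ to the left of $B$. Let $c$ be an isotropic Gaussian vector, scaled so that $\E\log|c_1|=0$. Then $\E\log|p_{g^{\mathsf T}c}|=\log|ge_k|$. Given an $r\times r$ contraction $\Pi$, define on $\mathbb W$
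$$u_\gamma(x)=\max\Big\{-k^4,\ \frac1k\inf_{g\in\mathcal G}\E\,D\big(p_{g^{\mathsf T}c}(A+y_1,B+y_2)+I\Pi J\big)\Big\},$$
where $(y_1,y_2)$ has law $\gamma$. This function is invariant and psh. By subadditivity of $\ell$, it satisfies the bounds on $u$ in Proposition \ref{flow} for $L\ge k^4$. Let $x_0=(A_0,B_0,0,0)$, where $(A_0,B_0)$ is a contractive lift of $T_0$, and put
$$\Psi_\iota=(1-\theta)u_\gamma+\theta u_{\gamma'}+R(\mu_A)+R(\mu_B)-K|x-x_0|^2+\epsilon_\iota\log|\Theta| .$$
We always take $r=o(n)$, and $\epsilon_\iota>0$ so small that the last term is at most $o(1)\log(2+|x|)$. Then $\Psi_\iota\le k^5-|x|^2$. We need two facts.

\smallskip
(U) \emph{A bounded sequence $x_\iota\in Z$ defines a pair $T\in\cC$, and $\lim\Psi_\iota(x_\iota)\le\Psi(T)$.}

Indeed, $I\Pi J$ is tame and null, so \eqref{usc} and \eqref{brown} handle $u_\gamma$ and $u_{\gamma'}$. Integrating \eqref{usc} over circles gives $\lim\int h\,d\mu_{A_\iota}\le\int h\,d\mu_A$ for $h=\log^+(|z-z_0|/t)$. The function $\chi$ and the translates of each term of $\kappa$ are constants plus positive superpositions of such $h$. So each term of $R$ can only increase on passing to $T$.

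\smallskip
(L) \emph{For $T\in\cC$ one can choose $r,\Pi,\epsilon_\iota$ and $x_\iota\in Z$ lifting $T$, such that $\mu_{A_\iota}\to\mu_A$ and each term of $\Psi_\iota(x_\iota)$ converges to the corresponding term of $\Psi(T)$.}

Start with a lift whose commutator has rank $o(n)$. Truncate its singular values at slowly growing levels to make it uniformly square integrable. Apply Lemma \ref{attain} to $A_\iota-z$ and to $B_\iota-z$, so that the eigenvalue distributions converge to $\mu_A$ and $\mu_B$. All these changes have rank $o(n)$.

Next make both spectra simple by arbitrarily small changes. As in \cite{MT}, add to $A$ a generic multiple of a nonderogatory matrix commuting with $B$. Then add a generic matrix of rank one to $A$, and finally add a generic multiple of $A$ to $B$. Factor $[A,B]=-I_0J_0$ with $\|I_0\|_2^2=\|J_0\|_2^2=\tau|[A,B]|\to0$.

Apply Lemma \ref{attain} to the family $p_c(A+y_1,B+y_2)$, with parameter $(c,y)$, to obtain $V,W$. Let $v$ be a tiny cyclic vector for $A$. Take $I=(v,I_0,V,0)$ and $J=\col(0,J_0,0,W)$, and choose $\Pi$ with $I\Pi J=VW$. The laws of $g^{\mathsf T}c$, $g\in\mathcal G$, are dominated by a multiple of one Gaussian, so the expectations converge uniformly in $g$. A small enough $\epsilon_\iota$ completes the proof of (L).

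\smallskip
\emph{Step 2: the marginals can be made diffuse.} Let $T\in\cC$ with $\Psi(T)>-K$. Choose the data as in (L), and let $x^*_\iota$ maximize $\Psi_\iota$ on $Z$. By (U) its limit $T^*$ satisfies $\Psi(T^*)\ge\Psi(T)$.

Fix $\iota$ and write $x^*_\iota=(A,B,I,J)$. For an integer $s\ge k^{10}$ let
$$u(B)=\frac12\iint\log(e^{-2s}+|z-z'|^2)\,d\mu_B\,d\mu_B .$$
Take $L=s^6$ and $\Phi=\Psi_\iota-L^{-20}u$. Since $u$ occurs in $R(\mu_B)$ with weight greater than $L^{-20}$, Proposition \ref{flow} applies. Use the family of Lemma \ref{poles} for $\mu_A$ and $Q=2$. As $x_\iota^*$ is a maximizer, we get
$$u(B)\ge\E\,u(B+Y)-1,\qquad Y=\sqrt{t_0}f_\xi(A).$$
The function $\zeta\mapsto u(\zeta B+Y)$ is subharmonic, and both $u$ and the law of $Y$ are invariant under unimodular scalars. Hence $\E u(B+Y)\ge\E u(Y)$. The eigenvalues of $Y$ are $\sqrt{t_0}f_\xi(a_l)$, so Lemma \ref{poles} gives
\begin{equation}\label{energybound}
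-sP_{\mu_B}(s)+C\log s\ \ge\ u(B)\ \ge\ -sP_{\mu_A}(s^2)-C\log s .
\end{equation}
Thus $P_{\mu_B}(s)\le P_{\mu_A}(s^2)+C(\log s)/s$. Proposition \ref{flow} and its proof are symmetric in $A$ and $B$, so the same holds with $A$ and $B$ exchanged. Both spectra are simple, so $P_{\mu_A}(s)$ and $P_{\mu_B}(s)$ tend to $1/n$ as $s\to\infty$. Iteration shows that both are at most $C(\log s)/s+1/n$.

By \eqref{energybound} and its mirror image, $u(A)$ and $u(B)$ are at least $-C\log s-s/n$. As in (U), this bound passes to the marginals of $T^*$. So the first marginal $\mu$ of $\nu:=\nu_{T^*}$ satisfies
\begin{equation}\label{diffuse}
P_\mu(s)\le C(\log s)/s\qquad(s\ge k^{10}).
\end{equation}

\emph{Step 3: moving the second coordinate.} Now fix $Q=k^{20}$, $s=k^{50}$ and $L=s^6$. Let $M,t_0$ be as in Proposition \ref{flow}, and define $c_2$ by $t_0=k^{-c_2}$. Carry out the construction (L) for $T^*$. Before its last paragraph, choose by Lemma \ref{poles} families adapted to $\mu_{A_\iota}$. They converge to a family adapted to $\mu$. By \eqref{diffuse}, the covariance condition of Lemma \ref{poles} holds for the limit family outside a set of $\mu^{\otimes Q}$-measure $Ck^{-10}$.

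If $q_\iota\to q$ is one of the poles, adaptedness and weak convergence give $D(A_\iota-q_\iota)\to D(A-q)>-\infty$. So $(A_\iota-q_\iota)^{-1}$ is tame. We may therefore include the family $p_c(A+y_1,B+\sqrt{t_0}f_\xi(A)+y_2)$, with parameter $(c,y,\xi)$, in the last application of Lemma \ref{attain}.

Let $\nu^\xi$ be the image of $\nu$ under $(z,w)\mapsto(z,w+\sqrt{t_0}f_\xi(z))$. By multiplicativity, \eqref{brown} extends to the rational functions involved. Apply Proposition \ref{flow} with $\Phi=\Psi_\iota-Mu_\gamma$ and $u=u_{\gamma'}$, and use (U) at $\theta+M$. This gives
\begin{equation}\label{almost}
\Sigma(\theta+M)\ge\Psi(T^*)+\frac Mk\Big(\E\,\cE_k^\flat(\nu^\xi*\gamma')-\cE^\flat_k(\nu*\gamma)\Big)-\frac ML .
\end{equation}

\emph{Step 4: a law of large numbers.} It remains to show that the bracket in \eqref{almost} is at least $-C$. Put $h_g=(\log|ge_k|)*\gamma'$ and
$$H(\lambda_1,\dots,\lambda_Q)=\inf_{g\in\mathcal G}\avg_jh_g(\lambda_j).$$
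The function $H$ is psh, and $-k^4\le H\le\avg_jh_1(\lambda_j)$. Let $(z_j,w_j)$ be independent samples from $\nu$, and let $y_j$ be independent Gaussians of variance $t'$. We claim that
\begin{align*}
\E\,\cE^\flat_k(\nu^\xi*\gamma')&\ge\E\,H\big((z_j,w_j+\sqrt{t_0}f_\xi(z_j))_j\big)\\
&\ge\E\,H\big((z_j,w_j+y_j)_j\big)-C\ \ge\ \cE_k^\flat(\nu*\gamma)-C .
\end{align*}
The first inequality moves an infimum inside an expectation. For the second, fix a sample satisfying the covariance condition. The vector $(\sqrt{t_0}f_\xi(z_j))$ then has the law of $(y_j)$ plus an independent Gaussian vector, and $H$ is psh. The other samples have probability $O(k^{-10})$ and contribute $O(1)$, because $H$ is bounded in $L^2$ by $Ck^4$. For the third, the functions $h_g-h_1$ are bounded by $k^4$, and they have a uniform $1$-net of cardinality at most $e^{k^9}$. By Hoeffding's inequality and a union bound, the expected maximal deviation of their sample means is $O(1)$.

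Since $\Psi(T^*)\ge\Psi(T)$ and $T$ was arbitrary, \eqref{incr} follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{dense}}]
Let $k$ run through $K,2K,4K,\dots$, and put $\beta_k=k^{-c_2-1}$. The usual comparison of the Mahler measure with the coefficients gives
$$\big((\log|p_c|)*\gamma_\beta\big)(\lambda)\ge\log|c|-Ck\log\big((2+|\lambda|)/\beta\big).$$
Hence $\int\log|ge_k|\,d(\nu_T*\gamma_{\beta_k})\ge\log\|g\|-Ck\log k$ when $\|T\|_2\le C$. For large $K$ and such $T$, it follows that
$$\cE_k^\flat(\nu_T*\gamma_{\beta_k})=\cE_k(\nu_T*\gamma_{\beta_k})\ge-Ck\log k .$$
By Lemma \ref{small}, $T_0\in\cC$. So $\Sigma(K,\gamma_{\beta_K})\ge-C\log K$.

Suppose $\Sigma(k,\gamma_{\beta_k})\ge-K/4$. Applying Lemma \ref{three}(b) with $l=2k$ to near-maximizers gives
$$\Sigma(2k,\gamma_{2\beta_k})\ge\Sigma(k,\gamma_{\beta_k})-C(\log k)/k .$$
Two applications of Proposition \ref{step} replace $\gamma_{2\beta_k}$ by $\gamma_{\beta_{2k}}$, at a further cost $C/k$. These losses are summable. By induction, $\Sigma(k,\gamma_{\beta_k})\ge-C\log K$ for all our $k$. Near-maximizers $T_k$ therefore satisfy
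$$\|T_k-T_0\|_2^2\le\frac{C\log K}{K},\qquad\cE_k(\nu_{T_k}*\gamma_{\beta_k})\ge-Ck\log K .$$
Let $T$ be a diagonal limit of the $T_k$. It is a commuting pair with $\|T-T_0\|_2^2\le C(\log K)/K$.

Fix $l$ and $g\in SL_{N_l}$. Lemma \ref{three}(b) gives $\int\log|ge_l|\,d(\nu_{T_k}*\gamma_{2\beta_k})\ge-Cl\log K$. The integrand is Lipschitz, so the smoothing is negligible as $k\to\infty$. By \eqref{usc}, the quantity $\int\log|ge_l|\,d\nu_{T}=\E D(p_{g^{\mathsf T}c}(T))$ is upper semicontinuous under diagonal limits. Thus $\cE_l(\nu_T)\ge-Cl\log K$ for every $l$, and $T$ has finite energy. Let $K\to\infty$.
\end{proof}

\section{The interpolation model -- proof of Theorem \ref{model} and Theorem \ref{main}}\label{interp}
Let $T$ be a commuting pair in $L^2(\cM)$, and write $\nu=\nu_T$ and $N=N_k$. We need an upper and a lower estimate for determinants. For a column $Z$ over $\cU$ we keep the notation $D(Z)=\tau\log|Z|$. By polar decomposition, $D(YZ)\le\ell(Y)+D(Z)$.

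\begin{lemma}\label{upper}
Let $(q_a)$ be a basis of $\cP_l$, let $\varphi=\frac1l\log\max_a|q_a|$, and let $\eta>0$. There are arbitrarily large multiples $k$ of $l$ such that
$$D\big(\col(p_1(T),\dots,p_N(T))\big)\le k\Big(\int\varphi\,d\nu+\eta\Big)$$
whenever $p_i\in\cP_k$ and $|p_i|\le e^{k\varphi}$ on $\C^2$.
\end{lemma}
\begin{proof}
In this proof, $O(\cdot)$ may depend on $q$ and $T$. Let $k=jl$. Each $p_i$ defines a homogeneous polynomial function of degree $j$ on the closed cone in $\C^{N_l}$ generated by the vectors $q(\lambda)$. This function is bounded by $1$ on the part of the cone inside the unit polydisc. By Cartan's Theorem B and the open mapping theorem, it extends holomorphically to the polydisc, with a bound on each smaller polydisc that is independent of $j$ (this argument is from \cite[Appendix]{Bost}). By Cauchy's estimates, $p_i=\sum_{|\alpha|=j}c_{i\alpha}q^\alpha$ with $|c_{i\alpha}|\le e^{o(k)}$.

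Fix a large integer $h$ and let $j=mh$. Each $\alpha$ dominates $m\beta$ for some multi-index $\beta$ with $|\beta|=h-N_l$. There are $b\le h^{N_l}$ such $\beta$. Thus $p_i=\sum_\beta r_{i\beta}q^{m\beta}$, where $r_{i\beta}$ has degree at most $k'=kN_l/h$ and coefficients at most $e^{o(k)+O(k')}$. Choose $\varsigma$ with $k'<2^\varsigma\le2k'$, and let $Y$ be the column of all $A^aB^{a'}$ with $a,a'<2^\varsigma$. Then
$$D(\col p_i(T))\le o(k)+O(k')+\ell(Y\otimes1_b)+D(\col q^{m\beta}(T)).$$
The matrix $Y\otimes1_b$ is a product of factors $\col(1,X^{2^i})\otimes1$, where $X\in\{A,B\}$ and $i<\varsigma$. Apply the highest powers first, so that the multiplicities are at most $b4^{\varsigma-i}$. Jensen's inequality gives $\ell(X\otimes1_R)\le\log(1+\sqrt R\|X\|_2)$. Hence $\ell(Y\otimes1_b)=O(k'\log2b)$. So the second and third terms are $O(k(\log h)/h)$.

For the last term, write $m=m_0m_1$ and $y=(q^{m_0\beta})_\beta$. By Gaussian averaging, there is a linear combination $P$ of the $y_\beta$ with $\int\big|\log(|P|/|y|)\big|\,d\nu\le C$. Put $Z_\beta=y_\beta(T)P(T)^{-1}$. With $g_i$ as in Proposition \ref{normal}(1),
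$$\ell(g_iZ_\beta g_i^{-1})\le1+D\big(\col(y_\beta,P)(g_iTg_i^{-1})\big)-D(P(T)).$$
By \eqref{usc}, the right side is at most $C$ for some $i$. Hence $\ell(Z_\beta^{m_1})\le Cm_1$ for large $m_1$, and
$$D(\col y_\beta(T)^{m_1})\le m_1D(P(T))+\sum_\beta\ell(Z_\beta^{m_1})\le(k-k')\int\varphi\,d\nu+Cbm_1 .$$
Now choose $h$, then $m_0$, and then $m_1$ large.
\end{proof}

\begin{lemma}\label{lower}
Let $(p_i)=ge_k$ with $g\in GL_N$. For every $\delta>0$ the functional \eqref{F} satisfies
$$F(T)\ge\cE_k(\nu)+\tfrac1N\log|\det g|-\log2N .$$
\end{lemma}
\begin{proof}
By Proposition \ref{normal} it suffices to treat $T^\natural$. Let $\pi$ be a probability measure on $(\C^2)^N$ with all marginals $\nu$. The pair $\operatorname{diag}(\lambda_1,\dots,\lambda_N)$, affiliated with a copy of $M_N\otimes L^\infty(\pi)$ in $\cM$, has distribution $\nu$. So it is approximately unitarily equivalent to $T^\natural$. Taking $V=N^{-1/2}\sum_je_{j1}$ gives $F(T^\natural)\ge\frac1N\int c\,d\pi$, where
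$$c=\tfrac12\log\det(\delta+Y^*Y),\qquad Y=N^{-1/2}\big(p_i(\lambda_j)\big)_{j,i}.$$
The function $c$ is continuous, symmetric, bounded below and of logarithmic growth. By multi-marginal Kantorovich duality \cite{Kel}, the supremum of $\frac1N\int c\,d\pi$ equals the infimum of $\int h\,d\nu$ over all $h$ with $\sum_jh(\lambda_j)\ge c$. For such $h$, the number $\mathcal V$ of Lemma \ref{three}(c) is at most $N^{N/2}/|\det g|$. That lemma completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{model}}]
Let $e=\inf_k\cE_k(\nu)/k$, and let $\eta>0$ be small in terms of $\varepsilon$. By Lemma \ref{three}(a) we can choose $l$ and $q=ge_l$, with $g\in SL_{N_l}$, such that $\log N_l\le\eta l$ and $\varphi=\frac1l\log\max_a|q_a|$ has $\int\varphi\,d\nu\le e+\eta$. Let $k$ be large and as in Lemma \ref{upper}.

\emph{The nodes.} Let $O=\{\max(|z|,|w|)>2\}$. Weyl's inequality gives $\int\log^+|z|\,d\nu\le\tau\log^+|A|\le\varepsilon$, and likewise for $w$. So $\nu(O)\le3\varepsilon$. Take $h=k(\varphi+\sqrt\eta\,1_O)$, and choose nodes $\lambda_i$ and polynomials $(p_i)=g'e_k$ as in the proof of Lemma \ref{three}(c). That lemma gives
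$$\tfrac1N\log|\det g'|\le k(2\eta+3\varepsilon\sqrt\eta).$$
Let $\theta$ be the proportion of nodes in $O$. Lemma \ref{three}(a) and Hadamard's inequality give
$$\tfrac1N\log|\det g'|\ge k(\theta\sqrt\eta-\eta).$$
Hence $\theta\le4\varepsilon$ and $\frac1N\log|\det g'|\ge-k\eta$.

\emph{An approximate intertwiner.} Let $H=\sum_ip_i(T)^*p_i(T)$. It has a bounded inverse, because $1$ lies in the span of the $p_i$. Since $|p_i|\le2e^h$, Lemma \ref{upper} gives $\frac12D(H)\le k(e+C\sqrt\eta)$. The pair $T'=H^{1/2}TH^{-1/2}$ equals $W^*(T\otimes1_N)W$ for the isometry $W=\col(p_i(T))H^{-1/2}$. So $T'$ lies in $L^2(\cM)$, and $\nu_{T'}=\nu$ by \eqref{brown}. Apply Lemma \ref{lower} to $T'$. For every $\delta>0$ we obtain a contraction $V$ such that
$$X=\sum_ip_i(T)H^{-1/2}Ve_{1i}=H^{-1/2}\sum_ip_i(T')Ve_{1i}$$
satisfies
$$\|X\|\le N,\qquad\tau\log(\delta+|X|^2)\ge-C\sqrt\eta\,k .$$
Take $\delta=2^{-k}$ and $\sqrt\eta\le c\varepsilon^2$. Then $|X|\ge2^{-\varepsilon k/8}$ outside a spectral projection of trace at most $\varepsilon$.

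Identify $\C^N$ with $\cP_k$ by taking $(p_i)$ as the standard basis, so that operators on $\cP_k$ become elements of $M_N\subset\cM$. Let $\cF$ be the span of the $p_i$ with $\lambda_i\notin O$, and let $P$ be the projection onto $\cF$. Replace $X$ by $XP$. Let $\Lambda=(\Lambda_1,\Lambda_2)$ be the diagonal pair on $\cF$ with joint eigenvalues $\lambda_i$, so that $\|\Lambda_j\|\le2$. For $p\in\cF\cap\cP_{k-1}$, interpolation gives $\Lambda_1p=zp$ and $\Lambda_2p=wp$. Let $P'$ be the projection onto $\cF\ominus(\cF\cap\cP_{k-1})$. Then the pair $E=TX-X\Lambda$ satisfies
$$E=EP',\qquad\|E\|_2\le CN .$$

\emph{Renorming.} In the manner of Rota \cite{Rota}, define a positive invertible $\Gamma$ on $\cF$ by
$$\Gamma^2=2^{\varepsilon k/2}\Big(4^{-k}+\sum_{\alpha\in\mathbb N^2}16^{-|\alpha|}\Lambda^{*\alpha}P'\Lambda^\alpha\Big).$$
Then $\|\Gamma\Lambda_j\Gamma^{-1}\|\le4$ and $\|E\Gamma^{-1}\|_2\le CN2^{-\varepsilon k/4}$. If $p\in\cF$ has degree at most $(1-\varepsilon)k$, then $P'\Lambda^\alpha p=0$ for $|\alpha|<\varepsilon k$. So $\|\Gamma p\|\le2^{-\varepsilon k/4}\|p\|$ for large $k$. Such $p$ form a space of dimension at least $(1-7\varepsilon)N$.

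In $P\cM P$ put $G=(X^*X+\Gamma^2)^{1/2}$ and $S_0=G\Lambda G^{-1}$. Let $V_1=XG^{-1}$ and $V_2=\Gamma G^{-1}$, so that $V_1^*V_1+V_2^*V_2=P$. Then
$$S_0=V_1^*TV_1-V_1^*(E\Gamma^{-1})V_2+V_2^*(\Gamma\Lambda\Gamma^{-1})V_2 .$$
On an affiliated subspace of trace at least $1-8\varepsilon$ we have $\|\Gamma\xi\|\le2^{-\varepsilon k/8}\|X\xi\|$. Hence $\|V_2\|_2\le C\sqrt\varepsilon$ for large $k$. By polar decomposition, $\|V_1-U\|_2\le C\sqrt\varepsilon$ for a unitary $U\in\cM$. Since $V_1$ and the entries of $T_0$ are contractions,
$$\|V_1^*TV_1-U^*T_0U\|_2\le\|T-T_0\|_2+C\sqrt\varepsilon .$$
Thus $S=US_0U^*$ satisfies $\|S-T_0\|_2\le C\sqrt\varepsilon$.

Finally, $S$ is the conjugate of $\Lambda\oplus0$ by the invertible element $U(G+1-P)$ of $\cM$. This element lifts to uniformly invertible matrices, and the finitely many spectral projections of $\Lambda\oplus0$ lift to mutually orthogonal projections. This gives a bounded commuting lift of $S$.
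\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
If the theorem fails, there are pairs of contractions in $M_{n_\iota}(\C)$ whose commutators tend to $0$ and whose distance from the commuting pairs is at least some $\varepsilon_0>0$. By compactness, $n_\iota\to\infty$. These pairs define a commuting pair of contractions $T_0$ in $\cM$. Theorems \ref{dense} and \ref{model} give pairs with bounded commuting lifts arbitrarily close to $T_0$, a contradiction.
\end{proof}

\section{Concluding Remarks}
\subsection{The connection with functional models}
The models of \cite{Sau} represent a commuting pair by multiplication operators on a Hardy space. The model of \S\ref{interp} is approximate and finite. It consists of the coordinate multiplications on a finite subset of $\C^2$, with the inner product given by $G^2$. In particular, the matrices $A',B'$ that we construct are simultaneously diagonalizable.

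\subsection{Future research}
\begin{enumerate}
\item[(I)] Can $A'$ and $B'$ be chosen to be contractions? The duality \eqref{dual} uses the Euclidean norm on $\mathbb W$, so our perturbation is controlled only in $L^2$.
\item[(II)] The proof gives no explicit $\delta(\varepsilon)$. Is there a polynomial bound?
\item[(III)] Does Theorem \ref{main} hold for three or more matrices? We know of no substitute for the symplectic form in that case.
\end{enumerate}

\end{document}
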